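\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{claim}[dfn]{Claim}

\newcommand{\uphar}{\mathbin{\upharpoonright}}
\newcommand{\conc}{{}^{\frown}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Col}{Col}

\title{Partition relations at all regular cardinals below $\Theta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove from $\AD^+$ that every uncountable regular cardinal $\kappa<\Theta$ satisfies $\kappa\to(\kappa)^{\xi}$ for all countable $\xi$, and that the polarized form of this relation holds for any countable set of such cardinals that is bounded in $\Theta$.
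\end{abstract}

\maketitle

\section{Introduction}

Partition relations with infinite exponent contradict the Axiom of Choice, but they are central to the theory of cardinals under determinacy.

\begin{dfn}
For a set of ordinals $H$, let $[H]^{\xi}$ be the set of increasing $\xi$-sequences from $H$. The relation
\[
\kappa\to(\kappa)^{\xi}_{\mu}
\]
says that every $F\colon[\kappa]^{\xi}\to\mu$ is constant on $[H]^{\xi}$ for some $H\subseteq\kappa$ of order type $\kappa$. The subscript is omitted when $\mu=2$.
\end{dfn}

An infinite cardinal with $\kappa\to(\kappa)^{2}$ is regular. Under $\AD$, many regular cardinals satisfy far stronger relations. Martin proved $\omega_1\to(\omega_1)^{\omega_1}$, and by work of Martin and Kunen the projective ordinals have the partition property for all countable exponents.\footnote{See \cite{Jackson} and \cite{Kleinberg} for these results.} Kechris, Kleinberg, Moschovakis and Woodin \cite{KKMW} found cofinally many $\kappa<\Theta$ with $\kappa\to(\kappa)^{\kappa}$. Polarized relations were obtained by Apter, Henle and Jackson \cite{AHJ} for regular cardinals below $\aleph_{\omega_1}$, and by Apter, Jackson and L\"owe \cite{AJL} for certain triples of consecutive cardinals. Each of these proofs needs a detailed description of the cardinals involved, in terms of pointclasses or ultrapowers.

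For an arbitrary regular cardinal, the known results come from inner model theory. Steel showed that in $L(\R)$, under $\AD$, the $\omega$-club filter on any uncountable regular $\kappa<\Theta$ is a normal measure, and Woodin derived the same conclusion from $\AD^+$.\footnote{See \cite{Outline} and \cite{SteelWoodin}. Related methods show that all uncountable cardinals below $\Theta$ are J\'onsson \cite{JKSW}.} This gives $\kappa\to(\kappa)^n$ for finite $n$. It leaves the problem of whether all these cardinals have infinite exponent partition properties. To our knowledge, this was open even for exponent $\omega$ and even in $L(\R)$.

We solve the problem for all countable exponents. The result below is restated and proved as Theorem \ref{main}.

\begin{thm}
Assume $\ZF+\AD^+$ and let $\xi<\omega_1$.
\begin{itemize}
\item If $\kappa<\Theta$ is an uncountable regular cardinal and $\mu<\kappa$, then $\kappa\to(\kappa)^{\xi}_{\mu}$.
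\item If $K$ is a countable set of uncountable regular cardinals with $\sup K<\Theta$, then every $F\colon\prod_{\kappa\in K}[\kappa]^{\xi}\to2$ is constant on a product $\prod_{\kappa\in K}[H_\kappa]^{\xi}$, where each $H_\kappa\subseteq\kappa$ has order type $\kappa$.
\end{itemize}
\end{thm}

Our proof bears some resemblance to the reflection argument of Gappo and Sargsyan \cite{GaSa} for the Chang model. They use $\mathsf{CH}$ to give a structure built from countable sequences of ordinals size $\omega_1$, and cut its code at a closure point. The countable sequences of the resulting structure are coded by reals that are generic over a model of $\ZFC$. Statements about them are then decided by the homogeneity of the collapse and pulled back along an elementary embedding.

The two halves of this argument have separate analogues here, with ultrapower maps in place of iteration maps. In Lemma \ref{codes}, coding sequences by generic reals turns a coloring of countable sequences into an $\infty$-Borel code. In Theorem \ref{reflection}, the evaluation of that code is compressed into a subset of $\kappa$, with the boldface $\mathsf{GCH}$ in the role of $\mathsf{CH}$, and this subset is cut at a closure point $\alpha$. The piece below $\alpha$ decides the color of every sufficiently thin sequence cofinal in $\alpha$.

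The new ingredient is clause (b) of Theorem \ref{reflection}, a bound on the number of traces that a wellordered family leaves on thin sequences. It makes the compression possible, and so carries the induction through limit exponents. Theorem \ref{reflection} does not use determinacy, and inner model theory enters the paper only through the statement of Theorem \ref{SW}.

\section{Reflection of $\infty$-Borel codes}

In this section we work in $\ZF+\DC$. An \emph{$\omega$-club} in $\kappa$ is an unbounded subset of $\kappa$ that contains the suprema of its increasing $\omega$-sequences. We write $W_\kappa$ for the filter generated by the $\omega$-clubs.

\begin{dfn}
Let $\xi<\omega_1$. An \emph{$\infty$-Borel code} for $\xi$-sequences is a sequence $c=\langle c_\delta\mid\delta<\theta\rangle$ of instructions, which define classes $B^c_\delta$ of $\xi$-sequences of ordinals. There are three kinds of instruction:
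\begin{itemize}
\item $c_\delta=({=},\beta,\gamma)$ with $\beta<\xi$, and then $B^c_\delta=\{s\mid s(\beta)=\gamma\}$;
\item $c_\delta=(\neg,\varepsilon)$ with $\varepsilon<\delta$, and then $B^c_\delta$ is the complement of $B^c_\varepsilon$;
\item $c_\delta=(\vee,D)$ with $D\subseteq\delta$, and then $B^c_\delta=\bigcup_{\varepsilon\in D}B^c_\varepsilon$.
\end{itemize}
A family of subsets of ${}^{\xi}\lambda$ is \emph{uniformly $\infty$-Borel} if there is one code $c$ such that every member of the family has the form $B^c_\delta\cap{}^{\xi}\lambda$.
\end{dfn}

\begin{dfn}
Let $K$ be a nonempty countable set of uncountable regular cardinals. A \emph{club system} is a sequence $C=\langle C_\kappa\mid\kappa\in K\rangle$ in which $C_\kappa$ is an $\omega$-club in $\kappa$ consisting of limit ordinals greater than $\omega$ and $\sup(K\cap\kappa)$. A \emph{shape} is a nondecreasing function $p\colon\xi\to K$ with $\xi<\omega_1$. We let $[C]^p$ be the set of all $\xi$-sequences $s$ such that for all $\beta<\xi$,
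\[
s(\beta)\in C_{p(\beta)}\quad\text{and}\quad s(\beta)>\sup\ran(s\uphar\beta).
\]
When $C$ is the largest club system, we write $[K]^p$ for $[C]^p$.
\end{dfn}

\begin{thm}\label{reflection}
Let $K$ be as above and let $\lambda=\sup K$. Suppose that
\begin{enumerate}
\item for each $\kappa\in K$, $W_\kappa$ is a $\kappa$-complete normal ultrafilter,
\item for each infinite $\gamma\leq\lambda$, every wellorderable family of subsets of $\gamma$ has size at most $|\gamma|$, and
\item for each $\xi<\omega_1$, every wellorderable family of subsets of ${}^{\xi}\lambda$ is uniformly $\infty$-Borel.
\end{enumerate}
Then the following hold for every shape $p\colon\xi\to K$.
\begin{enumerate}
\item[(a)] For every $X\subseteq{}^{\xi}\lambda$ there is a club system $C$ that is homogeneous for $X$, meaning that $[C]^p\subseteq X$ or $[C]^p\cap X=\emptyset$.
\item[(b)] For every wellorderable family $\mathcal{X}$ of subsets of ${}^{\xi}\lambda$ there is a club system $C$ such that for each infinite $\gamma\leq\lambda$,
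\[
\bigl|\{X\cap[C]^p\cap{}^{\xi}\gamma\mid X\in\mathcal{X}\}\bigr|\leq|\gamma|.
\]
\end{enumerate}
\end{thm}

\begin{proof}
We prove (a) and (b) together, for all shapes, by induction on $\xi$. Both conclusions persist when $C$ is shrunk. By countable choice and (1), one club system can meet countably many requirements of these kinds. The case $\xi=0$ is trivial.

\medskip
\noindent\emph{The successor step.}
Let $\xi=\eta+1$, $q=p\uphar\eta$ and $\kappa=p(\eta)$. For $X\subseteq{}^{\xi}\lambda$ and $\beta<\kappa$, set
\[
X^\beta=\{u\mid u\conc\langle\beta\rangle\in X\}.
\]
Given $\mathcal{X}$, let $C$ witness (b) for $q$ and the wellorderable family $\{X^\beta\mid X\in\mathcal{X},\ \beta<\kappa\}$. Fix an infinite $\gamma\leq\lambda$, and number the sets $X^\beta\cap[C]^q\cap{}^{\eta}\gamma$ by ordinals below $\gamma$. Then $X\cap[C]^p\cap{}^{\xi}\gamma$ is determined by the function that sends $\beta<\min(\gamma,\kappa)$ to the number of $X^\beta\cap[C]^q\cap{}^{\eta}\gamma$. These functions form a wellorderable family of subsets of $\gamma\times\gamma$, so (2) gives (b).

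For (a), take this $C$ for $\mathcal{X}=\{X\}$. For infinite $\gamma<\kappa$, the map
\[
\beta\longmapsto X^\beta\cap[C]^q\cap{}^{\eta}\gamma
\]
has fewer than $\kappa$ values, so exactly one of its fibers, say $A_\gamma$, belongs to $W_\kappa$. Shrink $C$ to $C'$ so that $C'_\kappa$ is contained in the diagonal intersection of the sets $A_\gamma$, and so that $C'$ is homogeneous for
\[
X^*=\{u\in{}^{\eta}\lambda\mid\{\beta<\kappa\mid u\in X^\beta\}\in W_\kappa\}.
\]
Let $u\conc\langle\beta\rangle\in[C']^p$. There is an infinite $\gamma<\beta$ with $\ran u\subseteq\gamma$. As $\beta\in A_\gamma$, we have $u\in X^\beta$ if and only if $u\in X^*$. Thus $C'$ is homogeneous for $X$.

\medskip
\noindent\emph{The limit step.}
Let $\xi$ be a limit ordinal, let $\omega^\rho$ be the last term of its Cantor normal form, and let $\nu=\sup\ran p$. We treat two cases in parallel:
\begin{itemize}
\item Case 1: $\nu\in\ran p$.
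\item Case 2: $\nu\notin\ran p$. Here every $s\in[K]^p$ is cofinal in $\nu$.
\end{itemize}
Choose an increasing sequence $\langle\xi_n\mid n<\omega\rangle$ cofinal in $\xi$ such that $\xi_n+\omega^\rho=\xi$ for all $n$. In Case 1, also require $p(\xi_0)=\nu$.

An \emph{$n$-stem} is a member of $[K]^{p\uphar\xi_n}$, and a \emph{stem} is an $n$-stem for some $n$. Let $p_n$ be the shape such that $p\uphar\xi_{n+1}=(p\uphar\xi_n)\conc p_n$. Its length is less than $\omega^\rho$. An \emph{$n$-block} is a member of $[K]^{p_n}$. By (a) for $p_n$, the sets $[C]^{p_n}$ generate an ultrafilter on the $n$-blocks. When $t$ is an $n$-stem, ``for almost all $b$'' refers to this ultrafilter. Note that $t\conc b$ is an $(n+1)$-stem for almost all $b$.\footnote{What follows is modeled on Mathias's criterion for Prikry genericity \cite{Mathias}, with blocks in place of ordinals. Henle \cite{Henle} used partition measures to define Prikry-type forcings with infinite blocks. Doubling a block, as in the next proof, is a standard device; see \cite{Kleinberg}.}

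\begin{claim}\label{diagonal}
Let $\langle Y_i\mid i<\nu\rangle$ be a sequence of sets of stems. There is a club system $C$ such that whenever $t$ is an $n$-stem, $t\conc b\in[C]^{p\uphar\xi_{n+1}}$ and $i<b(0)$,
\[
t\conc b\in Y_i\iff t\conc b'\in Y_i\text{ for almost all }b'.
\]
\end{claim}

\begin{proof}
It suffices to find $C$ for a fixed $n$. The \emph{$\kappa$-part} of an $n$-block consists of its entries at the positions where $p_n$ takes the value $\kappa$. Write $b\prec b'$ if, for each $\kappa\in\ran p_n$, the supremum of the $\kappa$-part of $b$ is less than the minimum of the $\kappa$-part of $b'$.

Consider the triples $(t,b,b')$ with $t\conc b\in[C]^{p\uphar\xi_{n+1}}$, $b'\in[C]^{p_n}$ and $b\prec b'$. Listing their entries in increasing order identifies these triples with the members of $[C]^q$, for a shape $q$ that does not depend on $C$. A union of two sets of ordinals of order type less than $\omega^\rho$ has order type less than $\omega^\rho$. So $q$ has length less than $\xi_n+\omega^\rho=\xi$. By (a) for $q$, fix $C$ such that the statement
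\begin{equation}\label{agree}
\forall i<b(0)\ \ (t\conc b\in Y_i\iff t\conc b'\in Y_i)\tag{$*$}
\end{equation}
has the same truth value for all these triples.

We find one triple for which it is true. Fix $t\in[C]^{p\uphar\xi_n}$ and let $\kappa=p_n(0)$. By recursion on the $\beta\in C_\kappa$ above $\sup\ran t$, define $b_\beta\in[C]^{p_n}$ with $b_\beta(0)=\beta$, always taking the least available entries. For each $\kappa'\in\ran p_n$ above $\kappa$, we require the $\kappa'$-part of $b_\beta$ to lie above the supremum of the $\kappa'$-parts chosen earlier. This is possible because $\kappa'$ is regular. By the normality of $W_\kappa$, there is $A\subseteq\kappa$ such that
\[
\{i<\beta\mid t\conc b_\beta\in Y_i\}=A\cap\beta
\]
for $W_\kappa$-almost all $\beta$. Choose two such ordinals $\beta<\beta'$ with $b_\beta\prec b_{\beta'}$. Then $(t,b_\beta,b_{\beta'})$ satisfies \eqref{agree}.

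So \eqref{agree} holds for all the triples. For a given $b$, almost all $b'$ satisfy $b'\in[C]^{p_n}$ and $b\prec b'$, and the claim follows.
\end{proof}

Call a set $Y$ of stems \emph{stable} if for every stem $t$,
\[
t\in Y\iff t\conc b\in Y\text{ for almost all }b.
\]
Each kind of instruction has a counterpart for stable sets.
\begin{itemize}
\item For $\beta<\xi$ and any ordinal $\gamma$, let $E_{\beta,\gamma}$ be the unique stable set that contains a stem $t$ of length greater than $\beta$ exactly when $t(\beta)=\gamma$. Stability determines its shorter members by a finite downward recursion. If $\gamma\geq\nu$, it is empty.
\item If $Y$ is stable, then so is its complement $\neg Y$ in the set of stems.
\item If $U$ is a union of stable sets, let $U^0=U$. For $\sigma>0$, let $U^\sigma$ be the set of stems $t$ such that $t\conc b\in\bigcup_{\tau<\sigma}U^\tau$ for almost all $b$. Then $\cl(U)=\bigcup_\sigma U^\sigma$ is stable. The \emph{rank} of $t\in\cl(U)$ is the least $\sigma$ with $t\in U^\sigma$.
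\end{itemize}

Now let $\mathcal{X}$ be a wellorderable family of subsets of ${}^{\xi}\lambda$. By (3), fix a code $c=\langle c_\delta\mid\delta<\theta\rangle$ for it. In Case 1, let $c^*$ be the image of $c$ in the ultrapower of $L[c]$ by $W_\nu$, formed with all functions in $V$. This ultrapower is wellfounded by $\DC$, so $c^*$ is a code. In Case 2, let $c^*=c$. Reading the instructions of $c^*$ as the three operations above, we obtain a stable set $Q_\delta$ for each $\delta$ less than the length of $c^*$.

We next compress this computation into a subset of $\nu$. Let $\mathcal{Y}$ be the wellorderable family consisting of the sets $Q_\delta$, the sets $E_{\beta,\gamma}$ for $\gamma\leq\nu$, and their complements. Choose a club system $C^0$ which, for every $n$, witnesses (b) for $p\uphar\xi_n$ and the restrictions of the members of $\mathcal{Y}$ to $n$-stems. By the \emph{trace} of a set of stems we mean its intersection with $\bigcup_n[C^0]^{p\uphar\xi_n}$. On the $n$-stems, the members of $\mathcal{Y}$ have at most $\nu$ traces. The full trace of a member of $\mathcal{Y}$ is therefore described by a function from $\omega$ to $\nu$, and by (2) there are at most $\nu$ full traces.

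Fix members $Y_i$ of $\mathcal{Y}$, for $i<\nu$, which represent all these traces, with $Y_0=\emptyset$. If $Y$ has the same trace as some $Y_i$, let $\#Y$ be the least such $i$. For each instruction $c^*_\delta=(\vee,D)$, form the set $\{\#Q_\varepsilon\mid\varepsilon\in D\}\subseteq\nu$. By (2) again, we can list these sets, together with $\emptyset$, as $\langle J_k\mid k<\nu\rangle$. Put
\[
U_k=\bigcup_{m\in J_k}Y_m.
\]
Almost all one-block extensions of a stem from $C^0$ are again from $C^0$. So, by induction on ranks, the trace of $\cl(U)$ depends only on the trace of $U$. It follows that $\#\cl(U_k)$ is defined for all $k$, and equals $\#Q_\delta$ whenever $J_k$ comes from $c^*_\delta$.

For $\alpha\leq\nu$, an \emph{$\alpha$-evaluation} of a code $e$ is a function $w$ from the length of $e$ into $\alpha$ such that:
\begin{itemize}
\item if $e_\delta=({=},\beta,\gamma)$, then $w(\delta)=\#E_{\beta,\gamma}$ when $\gamma<\alpha$, and $w(\delta)=0$ otherwise;
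\item if $e_\delta=(\neg,\varepsilon)$, then $w(\delta)=\#\neg Y_{w(\varepsilon)}$;
\item if $e_\delta=(\vee,D)$, then there is $k<\alpha$ such that $w[D]=J_k\cap\alpha$ and $w(\delta)=\#\cl(U_k)$.
\end{itemize}
By construction, $\delta\mapsto\#Q_\delta$ is a $\nu$-evaluation of $c^*$. In Case 2 it is thus a $\nu$-evaluation of $c$, and we call it $w_\nu$. In Case 1 we reflect it.

\begin{claim}\label{evaluations}
In Case 1, there are $A\in W_\nu$ and a sequence $\langle w_\alpha\mid\alpha\in A\rangle$ such that each $w_\alpha$ is an $\alpha$-evaluation of $c$.
\end{claim}

\begin{proof}
Let $R$ be the relational structure on $\nu$ consisting of the relation $m\in J_k$ and the graphs of the functions
\[
(\beta,\gamma)\mapsto\#E_{\beta,\gamma},\qquad i\mapsto\#\neg Y_i,\qquad k\mapsto\#\cl(U_k).
\]
Being an $\alpha$-evaluation of $e$ is an absolute property of $w$, $e$ and $R\uphar\alpha$. The function $\delta\mapsto\#Q_\delta$ is defined by recursion from $c^*$ and $R$, so it belongs to $L[c^*,R]$.

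The models $L[c,R\uphar\alpha]$ are uniformly wellordered, so {\L}o\'s's theorem holds for their ultraproduct by $W_\nu$. By normality, the functions $\alpha\mapsto\alpha$ and $\alpha\mapsto R\uphar\alpha$ represent $\nu$ and $R$, and the ultraproduct is $L[c^*,R]$. Hence for $W_\nu$-almost all $\alpha$, the model $L[c,R\uphar\alpha]$ contains an $\alpha$-evaluation of $c$. Let $w_\alpha$ be the least one in its canonical wellorder.
\end{proof}

It remains to see that evaluations are correct on a suitable club system. For $t\in U_k$, let $m_k(t)$ be the least $m\in J_k$ with $t\in Y_m$. Let $Z_k$ be the set of all stems $t\conc b$, with $t$ an $n$-stem and $b$ an $n$-block for some $n$, that satisfy the following:
\begin{itemize}
\item if $t\in\cl(U_k)\setminus U_k$, then $t\conc b\in\cl(U_k)$ and its rank is less than that of $t$;
\item if $t\in U_k$, then $t\conc b\in Y_{m_k(t)}$;
\item if $t\in U_k$ and we are in Case 1, then $m_k(t)<b(0)$.
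\end{itemize}
For every stem $t$, we have $t\conc b\in Z_k$ for almost all $b$. Shrink $C^0$ to a club system $C$ that satisfies Claim \ref{diagonal} for both $\langle Y_i\mid i<\nu\rangle$ and $\langle Z_k\mid k<\nu\rangle$. In Case 1, also arrange that $C_\nu\subseteq A$.

Let $s\in[C]^p$ and $\alpha=\sup\ran s$. Then $w_\alpha$ is defined: in Case 1 because $C_\nu$ is an $\omega$-club, and in Case 2 because $\alpha=\nu$. We say that $s$ \emph{settles in} $Y$ if $s\uphar\xi_n\in Y$ for all large $n$. This depends only on the trace of $Y$.

\begin{claim}\label{correct}
For all $\delta<\theta$, $s\in B^c_\delta$ if and only if $s$ settles in $Y_{w_\alpha(\delta)}$.
\end{claim}

\begin{proof}
We use induction on $\delta$. The case $c_\delta=({=},\beta,\gamma)$ follows from the definition of $E_{\beta,\gamma}$ and the fact that $s(\beta)<\alpha$.

Suppose that $c_\delta=(\neg,\varepsilon)$, and let $i=w_\alpha(\varepsilon)$. Since $i<\alpha$, we have $i<s(\xi_n)$ for all large $n$. For these $n$, Claim \ref{diagonal} and the stability of $Y_i$ give
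\[
s\uphar\xi_{n+1}\in Y_i\iff s\uphar\xi_n\in Y_i.
\]
So $s$ settles in exactly one of $Y_i$ and $\neg Y_i$, as required.

Suppose that $c_\delta=(\vee,D)$, and let $k<\alpha$ be as in the definition of an evaluation. By the induction hypothesis, it is enough to show that $s$ settles in $\cl(U_k)$ if and only if it settles in $Y_m$ for some $m\in J_k\cap\alpha$. The implication from right to left is clear.

Assume that $s$ settles in $\cl(U_k)$. For all large $n$ we have $k<s(\xi_n)$, and hence $s\uphar\xi_{n+1}\in Z_k$ by Claim \ref{diagonal}. Ranks cannot decrease forever, so $s\uphar\xi_n\in U_k$ for some such $n$. From then on the stems of $s$ remain in $U_k$, and $m_k(s\uphar\xi_n)$ does not increase. Let $m\in J_k$ be its eventual value. Then $s$ settles in $Y_m$. In Case 1, the last clause in the definition of $Z_k$ gives $m<\alpha$. In Case 2, $m<\nu=\alpha$.
\end{proof}

We now deduce (b). In Case 1, Claim \ref{correct} shows that $B^c_\delta\cap[C]^p\cap{}^{\xi}\gamma$ is determined by
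\[
\langle w_\alpha(\delta)\mid\alpha\in A,\ \alpha\leq\gamma\rangle,
\]
a subset of $(\gamma+1)\times\gamma$. By (2), at most $|\gamma|$ of these sequences occur as $\delta$ varies. In Case 2, $[C]^p\cap{}^{\xi}\gamma$ is empty for $\gamma<\nu$, and $B^c_\delta\cap[C]^p$ is determined by the ordinal $w_\nu(\delta)<\nu$.

For (a), carry out the construction with $\mathcal{X}=\{X\}$, and let $X=B^c_\delta\cap{}^{\xi}\lambda$. In Case 1 the function $\alpha\mapsto w_\alpha(\delta)$ is regressive, so we may shrink $C_\nu$ to make it constant there, with value $i$. In Case 2, let $i=w_\nu(\delta)$. Using (a) for each of the shapes $p\uphar\xi_n$, shrink $C$ so that every $[C]^{p\uphar\xi_n}$ is contained in $Y_i$ or disjoint from it. Then either all members of $[C]^p$ settle in $Y_i$ or none does. By Claim \ref{correct}, $C$ is homogeneous for $X$.
\end{proof}

\section{Partition relations under determinacy}

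We begin with the known results that supply the hypotheses of Theorem \ref{reflection}. The first was proved by Steel for $L(\R)$ and by Woodin in general.

\begin{thm}[Steel, Woodin; \cite{Outline,SteelWoodin}]\label{SW}
Assume $\ZF+\AD^+$.
\begin{itemize}
\item If $\kappa<\Theta$ is an uncountable regular cardinal, then $W_\kappa$ is a $\kappa$-complete normal ultrafilter.
\item If $\omega\leq\gamma<\Theta$, then there is no $\gamma^+$-sequence of distinct subsets of $\gamma$.
\end{itemize}
\end{thm}

We take $\R$ to be ${}^{\omega}\omega$. Recall that $\AD^+$ includes $\DC_{\R}$ and the statement that every set of reals has an $\infty$-Borel code. If $\AD^+$ holds and $T$ is a set of ordinals, then $L(T,\R)\models\AD^++\DC$.\footnote{See \cite{Larson} for the basic theory of $\AD^+$.}

\begin{thm}[Woodin; see \cite{CK,Larson}]\label{ODcodes}
Assume $\ZF+\AD^+$ and $V=L(T,\R)$, where $T$ is a set of ordinals. For any real $z$, every $\mathrm{OD}_{T,z}$ set of reals has an $\mathrm{OD}_{T,z}$ $\infty$-Borel code.
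\end{thm}

The next lemma passes from reals to countable sequences of ordinals. That sets of such sequences are $\infty$-Borel is due to Ikegami and Trang \cite{IT}, and the use of the cone measure goes back to Woodin. We include a proof of the uniform version that we need.

\begin{lem}\label{codes}
Assume $\ZF+\AD^+$ and $V=L(T,\R)$, where $T$ is a set of ordinals. Let $\omega\leq\lambda<\Theta$ and $\xi<\omega_1$. Then every wellorderable family of subsets of ${}^{\xi}\lambda$ is uniformly $\infty$-Borel.
\end{lem}

\begin{proof}
Let $\langle X_i\mid i<\chi\rangle$ enumerate the family, and fix a surjection $f\colon\R\to{}^{\xi}\lambda$. Both are $\mathrm{OD}_{T,z}$ for some real $z$. By Theorem \ref{ODcodes}, we can take the least $\mathrm{OD}_{T,z}$ code for each of the sets
\[
f^{-1}[X_i]\qquad\text{and}\qquad N_{\beta,\gamma}=\{y\in\R\mid f(y)(\beta)=\gamma\}.
\]
Let $S$ be a set of ordinals coding the indexed list of these codes. Then $f(y)\in L[S,y]$ for all reals $y$. Let $\psi(y,s,i)$ say that $y$ satisfies the code for $f^{-1}[X_i]$ and, for each $\beta<\xi$, the code for $N_{\beta,s(\beta)}$. This is absolute to transitive models of $\ZFC$ that contain $S$ and the parameters. For $y\in V$, it says that $f(y)=s\in X_i$.

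For a Turing degree $d$, let $\B_d$ be the Vop\v{e}nka algebra of $\mathrm{OD}_S$ sets of reals as computed in $L[S,d]$. We copy it canonically onto an ordinal $\eta_d$, and code it, with its name for the generic real, by a set of ordinals. Put $H_d=L[S,\B_d]$. Every real of $L[S,d]$ lies in a $\B_d$-generic extension of $H_d$. Under $\AD$, $\omega_1$ is inaccessible in every inner model of $\ZFC$, so $\eta_d<\omega_1$.

\begin{claim}
For $s\in{}^{\xi}\lambda$ and $i<\chi$, we have $s\in X_i$ if and only if, for a cone of $d$,
\[
H_d[s]\models{}\Vdash_{\Col(\omega,\eta_d)}\exists y\,\psi(y,s,i).
\]
\end{claim}

\begin{proof}
Suppose that $s=f(y)\in X_i$, and let $d$ compute $y$. There is an $H_d$-generic $G\subseteq\B_d$ with $y\in H_d[G]$. Since $s\in L[S,y]$, we have $H_d\subseteq H_d[s]\subseteq H_d[G]$. So $H_d[G]$ is a generic extension of $H_d[s]$ by a poset of size at most $|\eta_d|$, and this poset is absorbed by $\Col(\omega,\eta_d)$. The collapse is homogeneous, so its trivial condition forces that a witness exists.

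Conversely, $H_d[s]$ has only countably many subsets of $\eta_d$. Hence $V$ contains an $H_d[s]$-generic filter on $\Col(\omega,\eta_d)$. A witness $y$ in that extension shows that $s\in X_i$.
\end{proof}

The models $H_d[s]$ are wellordered uniformly in $d$. So their ultraproduct by the cone measure satisfies {\L}o\'s's theorem, and it is wellfounded by $\DC$. It has the form $L[j(S),\B,j(s)]$, where $j$ is the ultrapower map and $\B$ is represented by $d\mapsto\B_d$. Neither $j(S)$ nor $\B$ depends on $s$, and $j(s)=j\circ s$ by countable completeness. Let $S^*$ be a set of ordinals coding $j(S)$, $\B$ and $j\uphar\max(\lambda,\chi)$. By the claim, there is a formula $\varphi$ such that for all $s\in{}^{\xi}\lambda$ and $i<\chi$,
\[
s\in X_i\iff L[S^*,s]\models\varphi(S^*,s,i).
\]

By reflection, we may replace $L[S^*,s]$ with $L_\theta[S^*,s]$ for a single ordinal $\theta$. The elements of this structure are named by constructibility terms, which form a wellordered set independent of $s$. The usual recursion on terms and formulas expresses each statement about them as a wellordered Boolean combination of the statements $s(\beta)=\gamma$. This recursion is the required code.
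\end{proof}

The main theorem follows by combining these results with Theorem \ref{reflection}.

\begin{thm}\label{main}
Assume $\ZF+\AD^+$ and let $\xi<\omega_1$.
\begin{itemize}
\item If $\kappa<\Theta$ is an uncountable regular cardinal and $\mu<\kappa$, then $\kappa\to(\kappa)^{\xi}_{\mu}$.
\item If $K$ is a countable set of uncountable regular cardinals with $\sup K<\Theta$, then every $F\colon\prod_{\kappa\in K}[\kappa]^{\xi}\to2$ is constant on a product $\prod_{\kappa\in K}[H_\kappa]^{\xi}$, where each $H_\kappa\subseteq\kappa$ has order type $\kappa$.
\end{itemize}
\end{thm}

\begin{proof}
We may assume that $\xi>0$. Let $K\neq\emptyset$ be as in the second clause, and let $\lambda=\sup K$.

\begin{claim}\label{clubs}
For every shape $p\colon\zeta\to K$ and every $X\subseteq{}^{\zeta}\lambda$, some club system is homogeneous for $X$.
\end{claim}

\begin{proof}
Fix a prewellordering of $\R$ of length $\lambda$. Together with an enumeration of $\zeta$, it induces a surjection $f\colon\R\to{}^{\zeta}\lambda$. Let $T$ be a set of ordinals coding $\infty$-Borel codes for the prewellordering and for $f^{-1}[X]$. Then $L(T,\R)$ contains $K$, $p$ and $X$, and satisfies $\AD^+$, $\DC$ and $\lambda<\Theta$. In this model, Theorem \ref{SW} gives hypotheses (1) and (2) of Theorem \ref{reflection}, and Lemma \ref{codes} gives (3). So it contains a club system homogeneous for $X$. As $L(T,\R)$ contains all countable sequences from $\lambda$, this is a homogeneous club system in $V$ as well.
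\end{proof}

For a club system $C$, let $H_\kappa$ be the set of elements of $C_\kappa$ that are not limit points of $C_\kappa$. It has order type $\kappa$, and in an increasing sequence from $H_\kappa$ every entry exceeds the supremum of the earlier ones. Let $p$ list each member of $K$ exactly $\xi$ times, in order. Concatenation then maps $\prod_{\kappa\in K}[H_\kappa]^{\xi}$ into $[C]^p$. So Claim \ref{clubs} gives the second clause.

For the first clause, let $K=\{\kappa\}$ and $F\colon[\kappa]^{\xi}\to\mu$. Apply Claim \ref{clubs} to the shape $p\conc p$ to get $C$ homogeneous for
\[
X=\{s\conc s'\mid s,s'\in[\kappa]^{\xi}\text{ and }F(s)=F(s')\}.
\]
Divide $H_\kappa$ into $\kappa$ consecutive intervals of order type $\xi$. Since $\mu<\kappa$, two of them have the same color, and so $[C]^{p\conc p}\subseteq X$. Any two members of $[H_\kappa]^{\xi}$ lie below a third one, and therefore have the same color.
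\end{proof}

\begin{cor}
The conclusions of Theorem \ref{main} hold in $L(\R)$ whenever $L(\R)\models\AD$. They hold in the Chang model if there is a proper class of Woodin limits of Woodin cardinals.
\end{cor}

\begin{proof}
In both situations the model satisfies $\AD^+$. See \cite{Larson} for $L(\R)$. For the Chang model this is a theorem of Woodin; see \cite{GaSa}, where the same conclusion is also obtained from a hod pair.
\end{proof}

The exponent in Theorem \ref{main} cannot be raised to $\kappa$, since Martin and Paris showed that $\omega_2\to(\omega_2)^{\omega_2}$ fails under $\AD$ (see \cite{Kleinberg}). Nor can the restriction to $\kappa<\Theta$ be dropped: in $L(\R)$, the cardinal $\Theta$ is regular but not weakly compact \cite{KKMW}.

We close with some questions that our argument leaves unanswered. Does $\AD^+$ imply $\kappa\to(\kappa)^{\omega_1}$ for every uncountable regular $\kappa<\Theta$? Both Lemma \ref{codes} and the decomposition into $\omega$ many blocks use the countability of the exponent. Does Theorem \ref{main} follow from $\AD$ alone? Finally, Theorem \ref{reflection} makes no reference to $\Theta$. Goldberg and Sargsyan \cite{GoSa} showed that minimal Nairian models have a proper class of measurable cardinals. Do the hypotheses of Theorem \ref{reflection} hold at these cardinals? A positive answer would give infinite exponent partition relations above $\Theta$.

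\end{document}
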